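\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Two random walks on a transient graph\\ can avoid each other's paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\def\E{{\bf E}}
\def\P{{\bf P}}
\def\G{{\bf G}}
\def\Z{{\bf Z}}
\def\eps{\epsilon}

\begin{document}
\maketitle

\begin{abstract}
We prove that a graph is transient if and only if two simple random walks on it can be coupled so that only finitely many edges are ever crossed by both. The same holds for vertices when the degrees are bounded and the Green function satisfies a mild decay condition. In particular, two simple random walks on $\Z^3$ can be coupled so that their ranges are disjoint with positive probability, as Benjamini and Kozma showed for $\Z^4$. The coupling places the two walks on opposite sides of a single Gaussian free field.
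\end{abstract}

\section{Introduction}

P\'olya~\cite{polya} traced his work on random walks to a morning when he kept running into the same couple in the woods, and wondered how likely it was that this happened ``by accident and not on purpose''. On a Euclidean lattice, two independent walkers meet infinitely often exactly when a single walker is recurrent. Krishnapur and Peres~\cite{kp} found that on general graphs both implications fail. There are recurrent graphs, such as the comb, where independent walkers collide finitely often, and transient graphs where they collide infinitely often. Barlow, Peres and Sousi~\cite{bps} later gave a sufficient condition for infinitely many collisions, and Hutchcroft and Peres~\cite{hp} showed that recurrence suffices in reversible random graphs.

Here we ask what the walkers can achieve on purpose. They may plan their routes together, provided that each route, seen alone, is a simple random walk. In return we demand much more than the absence of collisions: each must stay off the path of the other, past and future. For this problem P\'olya's dichotomy holds on every graph.

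All graphs $\G=(V,E)$ below are infinite, connected, simple and locally finite. We write $p_n$ for the $n$-step transition function of simple random walk (SRW), and
\[ g(x,y)=\frac1{\deg(y)}\sum_{n\ge0}p_n(x,y) \]
for the Green function, which is symmetric.

\begin{definition}
A {\bf coupling from $x$ and $y$} is a pair of processes $X,Y$ on one probability space, such that $X$ is a SRW from $x$ and $Y$ is a SRW from $y$. A vertex is {\bf shared} if both walks visit it, and an edge is shared if both cross it, at any times and in either direction. We say that $\G$ has the {\bf edge avoidance property} if for all $x,y$ there is a coupling from $x$ and $y$ with almost surely finitely many shared edges. The {\bf vertex avoidance property} is defined in the same way.
\end{definition}

\begin{theorem}\label{thm:edge}
A graph has the edge avoidance property if and only if it is transient. In that case the coupling from $x$ and $y$ can be chosen so that, in addition,
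\[ \P[\mbox{some edge is shared}]\le C\,g(x,y)^{1/5}, \]
where $C$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:transitive}
Every transient vertex-transitive graph has the vertex avoidance property, and the couplings can be chosen so that the probability of disjoint ranges tends to $1$ as the distance from $x$ to $y$ tends to infinity. On $\Z^d$ with $d\ge3$, for any $x\ne y$ there is a coupling from $x$ and $y$ whose ranges are disjoint with positive probability.
\end{theorem}

Several comments are in order.
\begin{itemize}
\item Independent walks on $\Z^d$ share infinitely many vertices when $d\le4$, and finitely many when $d\ge5$; see Erd\H{o}s and Taylor~\cite{et} and Lawler~\cite{lawler}. The closest earlier work is that of Benjamini and Kozma~\cite{bk}, who constructed a coupling on $\Z^4$ whose ranges are disjoint with positive probability. Dimension four is borderline: independent walks intersect in the shell $R\le|z|\le2R$ with probability of order $1/\log R$. In $\Z^3$ this probability does not tend to zero, and the expected number of shared vertices in the shell is of order $R$. To our knowledge, the three-dimensional case was open.

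\item Transitivity is used only to bound the degrees and the Green function. Theorem~\ref{thm:vertex} gives a general condition, which covers supercritical percolation clusters, for example. Some condition is needed. An example in~\cite{kp} joins each integer $n\ge0$ to $n+1$ by $2^n$ disjoint paths of length two. This graph is transient, but every path to infinity visits all large integers.

\item Theorem~\ref{thm:transitive} has a consequence that does not mention couplings. Any set of paths in $\Z^3$ of probability greater than $1/2$ contains two paths with only finitely many common vertices. Thus no almost sure property of a single path can account for the infinitely many intersections of independent walks.

\item The proof uses the coupling of Lupu~\cite{lupu}, which places a Poisson process of finite paths inside the positive set of $\varphi+h$. Here $\varphi$ is the Gaussian free field and $h$ is a potential. We show that an infinite walk fits inside such a process, for a random $h$ that is small along any independent walk. The second walk is then built from $-\varphi$, with the auxiliary randomness reflected as well. Lupu's coupling was used for stochastic domination by Zhai~\cite{zhai}. Drewitz, Pr\'evost and Rodriguez~\cite{dpr} combined it with a sign flip near level zero to show that the sign clusters of $\varphi$ percolate.
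\end{itemize}

\section{Proof of Theorem~\ref{thm:edge}}

On a recurrent graph each walk crosses every edge, so all edges are shared under every coupling. From now on $\G$ is transient. The letters $C,c$ stand for positive constants that may change from line to line. In this section they are absolute.

We recall some potential theory; see~\cite{lp,woess}. For a path $\gamma=(\gamma_0,\dots,\gamma_n)$ with $n\ge0$, put
\[ w(\gamma)=\prod_{i=0}^n\frac1{\deg(\gamma_i)}. \]
Then $g(a,b)$ is the sum of $w(\gamma)$ over all paths from $a$ to $b$. For a finite set $B$ and $z\in B$, let $e_B(z)$ be the probability that SRW from $z$ never returns to $B$. Put $e_B=0$ off $B$. The walk from $v$ makes its last visit to $B$ at $z$ with probability $g(v,z)\deg(z)e_B(z)$, so
\begin{equation}\label{eq:lastexit}
\sum_{z}g(v,z)\deg(z)e_B(z)=\P_v[\mbox{the walk visits }B].
\end{equation}

The {\bf potential} of a measure $\mu$ on $V$ is $h(z)=\sum_v g(z,v)\mu(v)$. It is superharmonic, so it is finite everywhere if it is finite at one vertex. In that case, for a SRW $Y$ from $y$, the process $h(Y_n)$ is a nonnegative supermartingale. Its mean is the tail of a convergent series and tends to zero. Hence
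\begin{equation}\label{eq:super}
h(Y_n)\to0\ \mbox{ a.s.},\qquad \P\Big[\sup_n h(Y_n)>t\Big]\le \frac{h(y)}t\quad\mbox{for }t>0.
\end{equation}

The {\bf soup} of $\mu$ is the Poisson process of finite paths with intensity
\[ \nu_\mu(\gamma)=\tfrac12\,\mu(\gamma_0)\,\mu(\gamma_n)\,w(\gamma). \]
Let $\varphi$ be the Gaussian free field, that is, the centered Gaussian process on $V$ with covariance $g$. Let $U$ be a family of i.i.d.\ uniform variables on $(0,1)$, indexed by $V\cup E$ and independent of $\varphi$. For a real function $\psi$ on $V$, with positive part $\psi^+$, define
\begin{align*}
\Omega(\psi,U)&=\big\{uv\in E:\ U_{uv}<2\psi_u^+\psi_v^+\big\},\\
\Xi(\psi,U)&=\Big\{z\in V:\ U_z<\sum_{v\sim z}\sqrt{2\psi_z^+\psi_v^+}\Big\}.
\end{align*}
The set $\Xi$ will be needed only in Section~\ref{sec:vertex}.

\begin{lemma}\label{lem:soup}
Suppose that $\mu$ has finite potential $h$. The set of edges crossed by the soup of $\mu$ is stochastically dominated by $\Omega(\varphi+h,U)$. The set of endpoints of these edges is stochastically dominated by $\Xi(\varphi+h,U)$.
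\end{lemma}

\begin{remark}
The first assertion is a form of Lupu's coupling~\cite{lupu}; see also Lupu, Sabot and Tarr\`es~\cite{lst}. We include a proof of the version we need. It follows the random current argument of Lupu and Werner~\cite{lw}, and the description of soups by their crossing numbers due to Le Jan~\cite{lejan} and Werner~\cite{werner}.
\end{remark}

\begin{proof}
Fix a finite set $\Lambda\subset V$ and form a weighted graph on $\Lambda\cup\{*\}$ as follows. Keep the edges of $\G$ inside $\Lambda$, with weight $c_e=1$, and join each $z\in\Lambda$ to $*$ by an edge of weight $c_{z*}=\mu(z)$. For $r\in(0,\infty)^\Lambda$ put $r_*=1$ and
\[ J_{uv}=c_{uv}r_ur_v,\qquad A(r)=\exp\Big(-\frac12\sum_{z\in\Lambda}\deg(z)r_z^2\Big), \]
where degrees are those of $\G$. Call a family $n=(n_e)$ of nonnegative integers \emph{even} if $n(z)=\sum_{e\ni z}n_e$ is even at every $z\in\Lambda$, and hence also at $*$. Sample $r$ and an even family $n$ with joint density proportional to
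\begin{equation}\label{eq:current}
A(r)\prod_e \frac{J_e^{n_e}}{n_e!}.
\end{equation}
The computation in Step 1 shows that the total mass is finite. We build both the field and the paths from $(r,n)$.

\medskip\noindent\emph{Step 1: the field.}
Let $\omega$ contain all edges with $n_e>0$, and each other edge independently with probability $1-e^{-J_e}$. The edges with $n_e$ odd form a subgraph $F\subset\omega$ with even degrees. Summing over $n$, with $r,F,\omega$ fixed, gives the factor $\sinh J_e$ for $e\in F$, the factor $e^{-J_e}$ for $e\notin\omega$, and the factor
\[ (\cosh J_e-1)+(1-e^{-J_e})=\sinh J_e\qquad\mbox{for }e\in\omega\setminus F. \]
If $\omega$ has $k$ components on $\Lambda\cup\{*\}$, there are $2^{|\omega|-|\Lambda|-1+k}$ choices for $F$.

Give the component of $*$ the sign $+$, and give the other $k-1$ components independent fair signs. Let $\psi_z$ be $r_z$ times the sign of its component. Then $(\psi,\omega)$ has density proportional to
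\[ A(r)\prod_{uv\in\omega}2\sinh(J_{uv})\,{\bf 1}(\psi_u\psi_v>0)\prod_{e\notin\omega}e^{-J_e}. \]
The sum of this expression over $\omega$ is $A(r)\exp(\sum_{uv}c_{uv}\psi_u\psi_v)$. Therefore $\psi$ is Gaussian on $\Lambda$, with covariance $g_\Lambda$ and mean $\sum_{v\in\Lambda}g_\Lambda(\cdot,v)\mu(v)$, where $g_\Lambda$ is the Green function of SRW killed on leaving $\Lambda$. Given $\psi$, the edges belong to $\omega$ independently. An edge $uv$ inside $\Lambda$ with $\psi_u,\psi_v>0$ does so with probability
\begin{equation}\label{eq:open}
1-e^{-2\psi_u\psi_v}\le2\psi_u\psi_v.
\end{equation}

\noindent\emph{Step 2: the paths.}
Replace each edge $e$ by $n_e$ numbered copies. At each $z\in\Lambda$, pair up the $n(z)$ incident copies uniformly at random. For fixed $d$, the integral $\int_0^\infty r^{2j}e^{-dr^2/2}\,dr$ is proportional to $d^{-j}$ times the number of pairings of $2j$ objects. Integrating~(\ref{eq:current}) over $r$, we see that each paired configuration has probability proportional to
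\begin{equation}\label{eq:paired}
\prod_e\frac{c_e^{n_e}}{n_e!}\prod_{z\in\Lambda}\deg(z)^{-n(z)/2}.
\end{equation}
The pairings link the copies into closed loops in $\Lambda$ and into \emph{strands} from $*$ to $*$. Orient each strand by a fair coin, and delete its first and last edges to obtain a path in $\Lambda$.

Fix paths $\gamma^1,\dots,\gamma^m$ in $\Lambda$, not necessarily distinct. Let $N_e$ be the total number of times they use $e$, once both ends of each are joined to $*$. Consider a paired configuration together with an ordered list of $m$ distinct strands, oriented so as to give $\gamma^1,\dots,\gamma^m$. Remove these strands and renumber the remaining copies in order. The result is a paired configuration with multiplicities $n_e-N_e$, and each such configuration arises in exactly $\prod_e n_e!/(n_e-N_e)!$ ways. Compare the weights~(\ref{eq:paired}) before and after the removal, and include a factor $2^{-m}$ for the coins. This shows that the expected number of ordered lists of distinct strands giving $\gamma^1,\dots,\gamma^m$ is $\prod_i\nu_\mu(\gamma^i)$.

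These are the factorial moments of independent Poisson variables, and they determine the law. So the strands give the soup of $\mu$, restricted to paths in $\Lambda$.

\medskip\noindent\emph{Step 3: domination.}
Every strand lies in the component of $*$ in $\omega$, where $\psi>0$. By~(\ref{eq:open}), the edges crossed by the restricted soup are dominated by $\Omega(\psi,U)$, where $\psi=0$ on $V\setminus\Lambda$. As $\Lambda\uparrow V$, the restricted soup increases to the full soup, and $\psi$ converges in law to $\varphi+h$. Stochastic domination is preserved under weak limits in $\{0,1\}^E$, so the first assertion follows.

For the second, condition on $\psi=\varphi+h$. We can generate $\Omega(\psi,U)$ by letting each end of each edge $uv$ toss its own coin, with success probability $\min\{1,\sqrt{2\psi_u^+\psi_v^+}\}$, and keeping the edge if both coins succeed. A vertex $z$ lies on a kept edge only if one of its own coins succeeds. These last events are independent for different $z$, and have probability at most $\sum_{v\sim z}\sqrt{2\psi_z^+\psi_v^+}$.
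\end{proof}

We next cut a walk into finite pieces that fit inside a soup. The potential of this soup should be small at the starting point $y$ of the other walk. For the next two lemmas, fix $y$ and write
\[ f(z)=g(y,z). \]

\begin{lemma}\label{lem:piece}
Let $a\in V$ and $\lambda\ge1$, and let $X$ be a SRW from $a$. There are a bounded randomized stopping time $\tau\ge1$ and an event determined at time $\tau$, called success, with the following properties.
\begin{enumerate}
\item[(i)] Success has probability at least $1-3/\lambda$.
\item[(ii)] On success, $f(X_\tau)\le f(a)/2$.
\item[(iii)] Given success and $X_\tau=b$, the path $(X_0,\dots,X_\tau)$ equals $\gamma$ with probability at most $\lambda^2w(\gamma)/f(b)$, for every $\gamma$.
\end{enumerate}
If all degrees are at most $D$ and $f$ vanishes at infinity, we can also arrange that
\begin{enumerate}
\item[(iv)] on success, $f(X_\tau)>f(a)/(2D)$.
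\end{enumerate}
\end{lemma}

\begin{proof}
By~(\ref{eq:super}), $f(X_n)\to0$ almost surely. Hence there is a finite set $B$, containing $a$ and its neighbors, such that
\begin{equation}\label{eq:B}
\P_a[\mbox{the last visit to $B$ is at a vertex where }f>f(a)/2]\le\lambda^{-2}.
\end{equation}
Given the walk, mark each time $n$ independently with probability $q(X_n)$, where
\[ q(z)=\frac{\lambda e_B(z)}{1+\lambda e_B(z)}. \]
Time $0$ is not marked, because $e_B(a)=0$. Put
\[ u(z)=1-\frac{\lambda}{1+\lambda}\,\P_z[\mbox{the walk visits }B], \]
and let $P$ be the transition operator. On $B$ we have $u=1/(1+\lambda)$ and $Pu=(1+\lambda e_B)/(1+\lambda)$, while $u$ is harmonic off $B$. Thus $u=(1-q)Pu$ everywhere, and $u(X_n)\prod_{i<n}(1-q(X_i))$ is a bounded martingale. Also $u(X_n)\to1$, by~(\ref{eq:lastexit}) and~(\ref{eq:super}). So the probability that no time is marked equals $u(a)=1/(1+\lambda)$.

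Choose $N\ge1$ so that some time up to $N$ is marked with probability at least $1-1/\lambda$. Let $\tau$ be the minimum of $N$ and the first marked time. Put
\[ \kappa(b)=\deg(b)q(b),\qquad m(b)=\P[\tau\mbox{ is marked},\ X_\tau=b]. \]
For a path $\gamma$ from $a$ to $b$,
\begin{equation}\label{eq:path}
\P[\tau\mbox{ is marked},\ (X_0,\dots,X_\tau)=\gamma]\le w(\gamma)\kappa(b).
\end{equation}
Declare success if $\tau$ is marked and $b=X_\tau$ satisfies
\[ f(b)\le f(a)/2\qquad\mbox{and}\qquad m(b)\ge\lambda^{-2}f(b)\kappa(b). \]
Then (ii) is immediate, and (iii) follows on dividing~(\ref{eq:path}) by $m(b)$.

Summing~(\ref{eq:path}) over $\gamma$ gives $m(b)\le\lambda g(a,b)\deg(b)e_B(b)$. By~(\ref{eq:B}), the vertices that violate the first condition have total $m$-mass at most $1/\lambda$. By~(\ref{eq:lastexit}), those that violate the second have total $m$-mass at most
\[ \lambda^{-2}\sum_bf(b)\kappa(b)\le\lambda^{-1}\sum_bg(y,b)\deg(b)e_B(b)\le1/\lambda. \]
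This proves (i).

Finally, suppose that degrees are at most $D$ and that $f$ vanishes at infinity. By superharmonicity, the values of $f$ at adjacent vertices differ by a factor of at most $D$. Take $B=\{f>f(a)/(2D)\}$. This set is finite and contains $a$ and its neighbors. Every vertex of $B$ with a neighbor outside $B$ has $f\le f(a)/2$, so~(\ref{eq:B}) holds. Marks occur only in $B$, which gives (iv).
\end{proof}

Fix $\eps\in(0,1]$ and put $\lambda_k=k^2/\eps$. Let $X$ be a SRW from $x_0=x$. Cut it into consecutive pieces, the $k$th of which runs from $x_{k-1}$ to $x_k$ and is obtained from Lemma~\ref{lem:piece} with $a=x_{k-1}$ and $\lambda=\lambda_k$. The {\bf skeleton} $S$ records the vertices $x_k$ and which pieces are successful.

If the $k$th piece is successful, define
\begin{equation}\label{eq:mu}
\mu_k=\sqrt{2\lambda_k^3f(x_{k-1})}\,\left(\frac{\delta_{x_{k-1}}}{f(x_{k-1})}+\frac{\delta_{x_k}}{f(x_k)}\right).
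\end{equation}
Otherwise let $\mu_k=0$. Let $h$ be the potential of $\mu=\sum_k\mu_k$. It is a function of $S$, and
\begin{equation}\label{eq:hy}
h(y)=2\sum_{k\ \mathrm{successful}}\sqrt{2\lambda_k^3f(x_{k-1})}.
\end{equation}

Let $N_k$ be independent Poisson variables with means $\lambda_k$, independent of everything so far. Call the $k$th piece {\bf good} if it is successful and $N_k\ge1$. This fails with probability at most $4/\lambda_k$. So almost surely all but finitely many pieces are good. By (ii), $f(x_k)$ then decays geometrically, and~(\ref{eq:hy}) shows that $h$ is almost surely finite. If all pieces are good, then $f(x_k)\le2^{-k}g(x,y)$ for every $k$. Hence
\begin{equation}\label{eq:allgood}
\P\Big[\mbox{all pieces are good and }h(y)\le C\eps^{-3/2}g(x,y)^{1/2}\Big]\ge1-7\eps.
\end{equation}

\begin{lemma}\label{lem:walk}
The walk $X$, with its pieces and the variables $N_k$, can be coupled with $(\varphi,U)$ so that $S$ is independent of $(\varphi,U)$ and every edge of every good piece lies in $\Omega(\varphi+h,U)$. There is also such a coupling in which, instead, every vertex of every good piece lies in $\Xi(\varphi+h,U)$.
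\end{lemma}

\begin{proof}
Condition on $S$. By the strong Markov property the pieces are then independent. Let $\pi_k$ be the conditional law of the $k$th piece. If that piece is successful, (iii) and~(\ref{eq:mu}) give, for every path $\gamma$ from $x_{k-1}$ to $x_k$,
\[ \lambda_k\pi_k(\gamma)\le\frac{\lambda_k^3\,w(\gamma)}{f(x_k)}=\nu_{\mu_k}(\gamma). \]
To each good piece add $N_k-1$ further independent samples from $\pi_k$. Together with the good pieces, these paths form a Poisson process with intensity
\[ \sum_{k\ \mathrm{successful}}\lambda_k\pi_k\le\sum_k\nu_{\mu_k}\le\nu_\mu. \]

Let $T$ be the set of edges of the good pieces, and take $(\varphi,U)$ independent of $S$. By Lemma~\ref{lem:soup}, given $S$, the set $T$ is stochastically dominated by $\Omega=\Omega(\varphi+h,U)$. Therefore $(S,T)$ is dominated by $(S,\Omega)$ for the closed partial order in which $(s,t)\le(s',t')$ means that $s=s'$ and $t\subset t'$. By Strassen's theorem~\cite{kko}, these two pairs can be coupled with equal skeletons and with $T\subset\Omega$. Now sample the walk, its pieces and the $N_k$ from their conditional law given $(S,T)$, and sample $(\varphi,U)$ from its conditional law given $(S,\Omega)$.

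The proof for vertices is the same, since every piece has at least one edge.
\end{proof}

We can now build the coupling. Apply the construction to $X$ as above. Apply it also to a walk $Y$ from $y$, with the roles of $x$ and $y$ exchanged, and denote the resulting skeleton and potential by $S'$ and $h'$. The pair $(-\varphi,1-U)$ has the same law as $(\varphi,U)$. Use Lemma~\ref{lem:walk} to couple $X$ with $(\varphi,U)$ and $Y$ with $(-\varphi,1-U)$, making the two constructions conditionally independent given $(\varphi,U)$.

The skeleton $S$ is independent of $(\varphi,U)$, and is conditionally independent of $Y$ given $(\varphi,U)$. It is therefore independent of $Y$. By this and the symmetric statement,
\begin{equation}\label{eq:indep}
Y\mbox{ is independent of }S,\qquad X\mbox{ is independent of }S'.
\end{equation}
Put
\[ \psi=\varphi+h,\qquad\psi'=-\varphi+h',\qquad H=h+h'=\psi+\psi'. \]
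Suppose that an edge $uv$ lies in a good piece of each walk. Then $\psi$ and $\psi'$ are positive at $u$ and at $v$, and
\[ 1=U_{uv}+(1-U_{uv})<2\psi_u\psi_v+2\psi'_u\psi'_v\le2H(u)H(v). \]
So $h$ or $h'$ exceeds $1/3$ at an endpoint of this edge. Both walks visit that endpoint, which therefore belongs to the set
\[ W=\{Y_n:\ h(Y_n)>1/3\}\cup\{X_n:\ h'(X_n)>1/3\}. \]
By~(\ref{eq:indep}) and~(\ref{eq:super}), $W$ is almost surely finite. The pieces that are not good contain finitely many edges in all. Hence almost surely only finitely many edges are shared.

If all pieces of both walks are good and $W$ is empty, no edge is shared. Thus~(\ref{eq:super}), (\ref{eq:allgood}) and~(\ref{eq:indep}) give
\[ \P[\mbox{some edge is shared}]\le C\eps+C\eps^{-3/2}g(x,y)^{1/2}. \]
If $g(x,y)\le1$, take $\eps=g(x,y)^{1/5}$. Otherwise the bound in the theorem is trivial. This proves Theorem~\ref{thm:edge}. \qed

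\section{Disjoint Ranges and More Examples}\label{sec:vertex}

On a graph of bounded degree, the expected number of pairs $(m,n)$ with $X_m=Y_n$, for independent walks from $o$, is comparable to $\sum_zg(o,z)^2$. For coupled walks, any finite power of the Green function will do in place of the square, and much less suffices.

\begin{theorem}\label{thm:vertex}
Let $\G$ be a transient graph of bounded degree. Suppose that for some vertex $o$ and some $\alpha\in(0,1)$,
\begin{equation}\label{eq:decay}
\sum_{z\in V}\exp\big(-g(o,z)^{-\alpha}\big)<\infty.
\end{equation}
Then $\G$ has the vertex avoidance property. If $\G$ is also $2$-connected, then for any $x\ne y$ there is a coupling from $x$ and $y$ whose ranges are disjoint with positive probability.
\end{theorem}

\begin{proof}
Let $D$ bound the degrees and fix $\beta\in(\alpha/2,1/2)$. Constants may now depend on $D$ and $\beta$. For any $u,v$, the strong Markov property gives
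\begin{equation}\label{eq:harnack}
g(u,z)\ge\P_u[\mbox{the walk visits }v]\;g(v,z)\qquad\mbox{for all }z.
\end{equation}
So the function $\theta(z)=g(x,z)+g(y,z)$ is at most a constant multiple of $g(o,z)$. By~(\ref{eq:decay}) it vanishes at infinity.

Construct the coupling as in the previous section, but use property (iv) of Lemma~\ref{lem:piece} and the vertex version of Lemma~\ref{lem:walk}. We need a rate for the convergence $h(Y_n)\to0$. Put
\[ \Gamma=\sup_n\frac{h(Y_n)}{g(y,Y_n)^\beta}+\sup_n\frac{h'(X_n)}{g(x,X_n)^\beta}. \]

\begin{lemma}\label{lem:rate}
Almost surely $\Gamma<\infty$. With probability at least $1-C\eps$, all pieces of both walks are good and $\Gamma\le C\eps^{-5/2}g(x,y)^{1/2-\beta}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first supremum. Recall that $f=g(y,\cdot)$. Fix a vertex $v$ and a number $t>0$. By~(\ref{eq:super}), the probability that $g(v,Y_n)>tf(v)$ for some $n$ is at most $1/t$. If $B$ is a finite subset of $\{z:g(v,z)>tf(z)\}$, then two applications of~(\ref{eq:lastexit}) give
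\[ \P[Y\mbox{ visits }B]=\sum_zf(z)\deg(z)e_B(z)\le\frac1t\sum_zg(v,z)\deg(z)e_B(z)\le\frac1t. \]
So with probability at least $1-2/t$,
\begin{equation}\label{eq:interp}
g(v,Y_n)\le t\min\{f(v),f(Y_n)\}\le t\,f(v)^{1-\beta}f(Y_n)^\beta\qquad\mbox{for all }n.
\end{equation}

By~(\ref{eq:indep}), we may apply this to $v=x_{k-1}$ and $v=x_k$, with $t=\lambda_k$. Let $h_k$ be the potential of $\mu_k$. From~(\ref{eq:mu}), (\ref{eq:interp}) and (iv), with probability at least $1-4/\lambda_k$,
\begin{equation}\label{eq:hk}
\sup_n\frac{h_k(Y_n)}{f(Y_n)^\beta}\le C\lambda_k^{5/2}f(x_{k-1})^{1/2-\beta}.
\end{equation}
Almost surely this holds for all but finitely many $k$, and the right side is summable because $f(x_k)$ decays geometrically. For each remaining $k$ the left side is finite, by~(\ref{eq:harnack}) and the boundedness of $f$. This proves the first assertion.

With probability at least $1-C\eps$, all pieces are good and~(\ref{eq:hk}) holds for every $k$. Then $f(x_k)\le2^{-k}g(x,y)$, and summing over $k$ gives the second assertion.
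\end{proof}

Let $\Delta(z)=\max_{v\sim z}|\varphi_v-\varphi_z|$. For adjacent $v$ and $z$, the variance of $\varphi_v-\varphi_z$ is the wired effective resistance between them, which is at most $1$; see~\cite{lp}. Since $2\beta>\alpha$, condition~(\ref{eq:decay}) shows that for every $\delta>0$,
\[ \sum_z\P[\theta(z)^\beta\Delta(z)>\delta]\le2D\sum_z\exp\big(-\tfrac12\delta^2\theta(z)^{-2\beta}\big)<\infty. \]
By the Borel--Cantelli lemma, $\theta(z)^\beta\Delta(z)$ almost surely vanishes at infinity.

Suppose that a vertex $z$ lies in a good piece of each walk. Then it belongs to both $\Xi(\psi,U)$ and $\Xi(\psi',1-U)$. In particular $\psi_z$ and $\psi'_z$ are positive, so $|\varphi_z|\le H(z)$. For $v\sim z$, superharmonicity gives $H(v)\le DH(z)$, and therefore
\[ \psi_v^++(\psi'_v)^+\le H(v)+|\varphi_v|\le(D+1)H(z)+\Delta(z). \]
Adding the two inequalities that define $\Xi$, and using the Cauchy--Schwarz inequality, we get
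\begin{align*}
1&<\sum_{v\sim z}\Big(\sqrt{2\psi_z\psi_v^+}+\sqrt{2\psi'_z(\psi'_v)^+}\Big)\\
&\le D\sqrt{2H(z)\big((D+1)H(z)+\Delta(z)\big)}.
\end{align*}
Both walks visit $z$, so $H(z)\le\Gamma\theta(z)^\beta$. Thus
\begin{equation}\label{eq:conflict}
1<2D^2\,\Gamma\,\big((D+1)\Gamma\theta(z)^{2\beta}+\theta(z)^\beta\Delta(z)\big).
\end{equation}
The right side almost surely vanishes at infinity, so~(\ref{eq:conflict}) holds for only finitely many $z$. The pieces that are not good contain finitely many vertices. This proves the vertex avoidance property.

\medskip
Now let $\G$ be $2$-connected and let $x\ne y$. There is a finite set $K_0$, containing $x$ and $y$, which with positive probability contains all shared vertices. Choose a finite $2$-connected subgraph $K$ that contains $K_0$ and its neighbors. (Any two edges lie on a common cycle, so a union of cycles through one fixed edge will do.)

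A last visit to $K$ cannot occur in $K_0$. Hence there are times $m,n$ and distinct vertices $u,v$ of $K$ for which the following event has positive probability: the last visits to $K$ are $X_m=u$ and $Y_n=v$, and the paths $(X_{m+i})_{i\ge0}$ and $(Y_{n+i})_{i\ge0}$ are disjoint. Restricted to this event, the joint law of these two paths is a nonzero measure whose marginals are at most $\P_u$ and $\P_v$.

By Menger's theorem, $K$ contains two disjoint paths joining $\{x,y\}$ to $\{u,v\}$, in one order or the other. Attach them in front of the infinite paths starting at $u$ and $v$, and multiply the measure by a small constant. We obtain a measure $\rho$ of mass $s\in(0,1)$ on pairs of disjoint paths from $x$ and $y$, with marginals $\rho_1\le\P_x$ and $\rho_2\le\P_y$. Then
\[ \rho+\frac1{1-s}\,(\P_x-\rho_1)\otimes(\P_y-\rho_2) \]
is the required coupling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transitive}]
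By theorems of Gromov, Trofimov and Varopoulos, a transient vertex-transitive graph has at least cubic growth and satisfies $\sup_zp_n(o,z)\le Cn^{-3/2}$; see Woess~\cite{woess}, Sections 5 and 14. Here constants may depend on the graph. The $\ell^4$ norm of $p_n(o,\cdot)$ is therefore at most $Cn^{-9/8}$, and summing over $n$ gives
\[ \sum_zg(o,z)^4<\infty. \]
So~(\ref{eq:decay}) holds for every $\alpha\in(0,1)$, and Theorem~\ref{thm:vertex} applies. Since $\Z^d$ is $2$-connected, the last assertion of Theorem~\ref{thm:transitive} follows too.

It remains to let the distance from $x$ to $y$ tend to infinity, so that $g(x,y)\to0$. In the proof above take $\beta=1/4$ and $\eps=g(x,y)^{1/20}$. By Lemma~\ref{lem:rate}, with probability tending to $1$, all pieces are good and $\Gamma\le Cg(x,y)^{1/8}$. By transitivity, uniformly in $x$ and $y$ we have $\theta\le C$ and
\[ \E\Big[\sup_z\big(\theta(z)^{1/4}\Delta(z)\big)^{16}\Big]\le C\sum_z\theta(z)^4\le C. \]
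Hence, with probability tending to $1$, no vertex satisfies~(\ref{eq:conflict}) and the ranges are disjoint.
\end{proof}

Condition~(\ref{eq:decay}) holds whenever $g(o,\cdot)\in\ell^p$ for some finite $p$. The following graphs therefore have the vertex avoidance property as well.
\begin{itemize}
\item Every graph of bounded degree with $\sup_zp_n(o,z)\le Cn^{-1-\delta}$ for some $\delta>0$. Indeed, the $\ell^p$ norm of $p_n(o,\cdot)$ is then at most $Cn^{-(1+\delta)(1-1/p)}$, which is summable for large $p$.
\item Almost every infinite cluster of supercritical bond percolation on $\Z^d$ with $d\ge3$. There $g(o,z)=O(|z|^{2-d})$, by Barlow and Hambly~\cite{bh}.
\end{itemize}

\begin{remark}
In $\Z^3$ the walkers have to plan ahead, as a standard capacity argument shows. Suppose that, given the past of both walks up to any time, each continues as a SRW. Condition on the past up to time $m$, let $n$ be large, and put $B=\{Y_n,\dots,Y_{2n}\}$. The sum of $g(Y_i,Y_j)$ over $n\le i,j\le2n$ has mean at most $Cn^{3/2}$. So with probability at least $1/2$, the set $B$ has capacity at least $c\sqrt n$, and both $B$ and $X_{2n}$ lie within distance $C\sqrt n$ of the origin. By~(\ref{eq:lastexit}), $X$ then visits $B$ with probability at least $c$. Thus, for every $m$, the conditional probability of infinitely many shared vertices is at least $c/2$. By L\'evy's zero--one law, this event is almost sure.
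\end{remark}

\section{Questions}

\begin{itemize}
\item Does every transient graph of bounded degree have the vertex avoidance property? Our proof needs~(\ref{eq:decay}) to control the vertices where the field is near zero but has a very large gradient. It leaves open barely transient graphs, such as those of polynomial growth whose Green function decays like $1/\log$ of the distance.

\item Can three simple random walks on $\Z^3$ be coupled so that their ranges are pairwise disjoint with positive probability? The two signs of the field make room for only two.

\item Can two Brownian motions in three dimensions, started at different points, be coupled to have disjoint ranges with positive probability? We have no lower bound on the distance between our two paths that survives in the scaling limit.

\item What is the best exponent in place of $1/5$ in Theorem~\ref{thm:edge}?
\end{itemize}

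\end{document}
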